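\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}
\def\Isom{\operatorname{Isom}}
\def\Id{\operatorname{Id}}
\def\Sh{\operatorname{Sh}}
\def\B{\mathcal B}

\title{Almost-isometries detect commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
All cocompact lattices in a semisimple Lie group are quasi-isometric. We show that quasi-isometries with multiplicative constant one tell them apart: a group with a Cayley graph almost-isometric to a Cayley graph of such a lattice is commensurable with it, up to finite kernels. This follows from a rigidity theorem for arbitrary geometric actions of irreducible lattices. As another application, two closed negatively curved $3$-manifolds of nonconstant curvature have almost-isometric universal covers if and only if they have finite covers with the same marked length spectrum.
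\end{abstract}
\maketitle

\section{\bf Introduction}

An {\it almost-isometry} is a coarsely onto map that changes distances by a bounded additive amount. It is natural to ask what such maps can see that quasi-isometries cannot. Lattices in semisimple Lie groups are a good test. Irreducible nonuniform lattices are determined up to commensurability by their quasi-isometry type, by work of Schwartz, Eskin and others \cite{Sc,Es,Fa}. For cocompact lattices this fails completely, since each is quasi-isometric to the symmetric space. We show that almost-isometries restore the missing rigidity.

In negative curvature, {\it equivariant} almost-isometries are well understood: one exists exactly when the marked length spectra agree \cite{Fu}. Kar, Lafont and Schmidt \cite{KLS} began the study of almost-isometries of universal covers with no equivariance assumption. They proved that volume entropy is invariant, and obtained rigidity for special metrics, such as quaternionic hyperbolic ones. For real hyperbolic space see Kinneberg \cite{Ki}. General metrics have been understood in dimension two, where there is no rigidity. Lafont, Schmidt and van Limbeek \cite{LSvL} showed that negatively curved closed surfaces of equal entropy always have almost-isometric universal covers. The following questions come from \cite{KLS}.

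\begin{ques}\label{q1}
Do closed negatively curved manifolds with almost-isometric universal covers have isometric universal covers?
\end{ques}

\begin{ques}\label{q2}
Do quasi-isometric finitely generated groups always have almost-isometric Cayley graphs, for suitable finite generating sets?
\end{ques}

Let $S$ be a symmetric space of noncompact type, and let $G$ be the identity component of $\Isom(S)$. From now on, {\it all lattices are cocompact}. A {\it model space} for a lattice $\Gamma<\Isom(S)$ is a proper geodesic space $X$ with a proper cocompact isometric $\Gamma$-action. Pulling back its metric by a coarsely equivariant quasi-isometry $S\to X$ gives a pseudometric $d_X$ on $S$, well defined up to bounded error. We call $X$ {\it coarsely symmetric} if
$$\sup\big\{|d_X(gx,gy)-d_X(x,y)| : g\in G,\ x,y\in S\big\}<\infty .$$
By \cite{AM}, this means that $d_X$ is at bounded distance from a $G$-invariant Finsler metric. A quasi-isometry $f:X\to Y$ between model spaces for $\Gamma$ and $\Lambda$ is {\it virtually equivariant} if there is an isomorphism $\rho:\Gamma_0\to\Lambda_0$ of finite index subgroups such that the distance from $f(\gamma x)$ to $\rho(\gamma)f(x)$ is bounded over all $\gamma\in\Gamma_0$ and $x\in X$.

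\begin{thm}\label{main}
Suppose $S\neq\mathbb H^2$. Let $X$ and $Y$ be model spaces for lattices $\Gamma,\Lambda<\Isom(S)$, with $\Gamma$ irreducible. If $X$ is not coarsely symmetric, then every almost-isometry $X\to Y$ is virtually equivariant. In particular, if one exists, then $\Lambda$ is commensurable with a conjugate of $\Gamma$.
\end{thm}

The exceptions are necessary. If $X$ is coarsely symmetric, then every element of $G$ is an almost-isometry of $X$. The examples of \cite{LSvL} rule out $\mathbb H^2$, and products with one symmetric factor rule out reducible lattices. Nothing is lost by assuming that $\Lambda$ is a lattice, since every group quasi-isometric to $S$ is one modulo a finite kernel.

We prove separately that a locally finite graph is never coarsely symmetric (Theorem \ref{graphs}). This leads to a statement with no exceptional cases.

\begin{thm}\label{cayley}
Let $\Gamma$ be a cocompact lattice in a connected semisimple Lie group with finite center, and let $\Lambda$ be any finitely generated group. If some Cayley graph of $\Lambda$ is almost-isometric to some Cayley graph of $\Gamma$, then, modulo finite normal subgroups, $\Gamma$ and $\Lambda$ have isomorphic subgroups of finite index.
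\end{thm}

So the answer to Question \ref{q2} is ``no''. The fundamental groups of any two incommensurable closed hyperbolic $3$-manifolds are a counterexample.

For Question \ref{q1}, say that a closed negatively curved manifold has {\it symmetric type} if it has dimension at least three and is homotopy equivalent to a closed negatively curved locally symmetric manifold. By geometrization, every closed negatively curved $3$-manifold has symmetric type.

\begin{thm}\label{manifolds}
Let $M,M'$ be closed negatively curved Riemannian manifolds, with $M$ of symmetric type. The following are equivalent:
\begin{enumerate}
\item $\tilde M$ and $\tilde M'$ are almost-isometric;
\item for every $K>1$, they are $(K,C)$-quasi-isometric for some $C$;
\item $\tilde M$ and $\tilde M'$ are isometric symmetric spaces, or $M$ and $M'$ have finite covers with the same marked length spectrum.
\end{enumerate}
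If $M$ is not locally symmetric, then $\pi_1(M)$ has finite index in the almost-isometry group $AI(\tilde M)$.
\end{thm}

For these manifolds, this reduces Question \ref{q1} to the marked length spectrum conjecture of Burns and Katok \cite{BK}. We do not prove that conjecture, but its known cases give the following. Both parts fail for surfaces \cite{LSvL}.

\begin{cor}\label{isometric}
Let $(M,g)$ be a closed negatively curved manifold of symmetric type.
\begin{enumerate}
\item There is a $C^\infty$ neighborhood of $g$ in which every metric $g'$ with $(\tilde M,\tilde g')$ almost-isometric to $(\tilde M,\tilde g)$ is isometric to $g$.
\item Let $(M',g')$ be closed and negatively curved, and suppose that $g$ and $g'$ are conformal to locally symmetric metrics. If the universal covers are almost-isometric, then they are isometric.
\end{enumerate}
\end{cor}

In rank one we find the exact multiplicative constant at which rigidity stops. Write $\tau_X(\gamma)$ for the stable translation length in $X$. Let $r^-(X)$ and $r^+(X)$ be the infimum and supremum of $r_X(\gamma)=\tau_X(\gamma)/\tau_S(\gamma)$ over the elements of infinite order.

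\begin{thm}\label{gap}
Suppose that $S\ne\mathbb H^2$ has rank one, and let $X,Y$ be model spaces for lattices $\Gamma,\Lambda<\Isom(S)$.
\begin{enumerate}
\item The least multiplicative constant of a quasi-isometry $X\to Y$ that is not virtually equivariant is
$$K_*=\max\big\{r^+(Y)/r^-(X),\ r^+(X)/r^-(Y)\big\}.$$
\item If $X$ is not coarsely symmetric, there is $\epsilon>0$ such that, for all $C$, every $(1+\epsilon,C)$-quasi-isometry $X\to Y$ is an almost-isometry. Moreover, $AI(X)$ is a lattice in $\Isom(S)$.
\item If $X$ and $Y$ admit quasi-isometries with multiplicative constants tending to one, then they are almost-isometric.
\end{enumerate}
\end{thm}

The existence of a gap as in (3) was also asked about in \cite{KLS}, and was proved for surfaces in \cite{LSvL}. The last assertion of (2) is related to work of Farb and Weinberger \cite{FW} and of Hao \cite{Hao}. They study the isometries, respectively almost-isometries, that commensurate the deck group. The point of Theorem \ref{main} is that there are no others.

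Section \ref{sec-prelim} collects the results we quote. Section \ref{sec-main} proves Theorem \ref{main} and its applications in rank one. Section \ref{sec-word} treats graphs and proves Theorem \ref{cayley}. Section \ref{sec-remarks} contains remarks and open questions.

\section{\bf Preliminaries}\label{sec-prelim}

Write $S=S_1\times\cdots\times S_k$ and $G=G_1\times\cdots\times G_k$ for the decompositions into irreducible and simple factors. The metric $d_0$ on $S$ comes from a multiple of the Killing form, so $\Isom(S)=\operatorname{Aut}(G)$. Fix $o\in S$, with stabilizer $G_o$, and an Iwasawa decomposition $G=NAG_o$.

\subsection{\bf Model spaces}

A map is a {\it $(K,C)$-quasi-isometry} if its image is $C$-dense and it takes points at distance $t$ to points at distance between $t/K-C$ and $Kt+C$. When $K=1$ it is a {\it $C$-almost-isometry}. We write $f\sim f'$ for maps at bounded distance. The groups of self quasi-isometries and self almost-isometries modulo $\sim$ are denoted $QI(X)$ and $AI(X)$.

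In our proofs we may pass to finite index subgroups. So, unless stated otherwise, $\Gamma$ and $\Lambda$ are torsion-free and contained in $G$. The maps $S\to X$ and $S\to Y$ can then be chosen equivariant, so that $d_X$ is $\Gamma$-invariant and $d_Y$ is $\Lambda$-invariant. Both are quasi-isometric to $d_0$ via the identity. We replace $X$ and $Y$ by the almost-isometric spaces $(S,d_X)$ and $(S,d_Y)$. Thus quasi-isometries $X\to Y$ become quasi-isometries of $S$. Continuity, convergence and distances between maps always refer to $d_0$.

Since $d_Y$ is bounded on pairs at bounded $d_0$-distance, the following is immediate.

\begin{lem}\label{limits}
If $f:X\to Y$ is a $(K,C)$-quasi-isometry, so is $\lambda f\gamma$ for all $\lambda\in\Lambda$ and $\gamma\in\Gamma$. Given $K,C,R$, there is $C'$ such that any map within distance $R$ of a locally uniform limit of $(K,C)$-quasi-isometries $X\to Y$ is a $(K,C')$-quasi-isometry $X\to Y$.
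\end{lem}

By center of mass smoothing, each quasi-isometry of $S$ is at bounded distance from a Lipschitz one, with control on all constants. By Arzel\`a--Ascoli, a uniformly Lipschitz sequence of maps that move $o$ a bounded amount has a convergent subsequence.

\subsection{\bf Quasi-isometries of symmetric spaces}

We use five facts.

\begin{enumerate}
\item[(Q1)] Every quasi-isometry of $S$ is at bounded distance from a map $\pi\circ(f_1\times\cdots\times f_k)$. Here $\pi$ is an isometry permuting factors, $f_i$ is a quasi-isometry of $S_i$, and $f_i$ is an isometry if $S_i$ has higher rank. All constants depend only on the original ones \cite{KL1}.

\item[(Q2)] A $(K,C)$-quasi-isometry of $S$ at bounded distance from the identity is within distance $D(K,C)$ of it, and $\Isom(S)\to QI(S)$ is injective. (The second statement is classical. The first follows from it, from (Q1), and from the rank one case proved in \cite[Section 2]{KLS}.)

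\item[(Q3)] A finitely generated group quasi-isometric to $S$ maps with finite kernel onto a lattice in $\Isom(S)$; see \cite{KL2}.

\item[(Q4)] If $S\neq \mathbb H^2$, an isomorphism from an irreducible lattice onto a lattice in $G$ is conjugation by an isometry \cite{Mo}. Hence, for $\Gamma$ irreducible, $f:X\to Y$ is virtually equivariant if and only if $f\sim s$ for some $s\in\Isom(S)$ with $s\Gamma s^{-1}$ commensurable with $\Lambda$. There are countably many such $s$.

\item[(Q5)] Let $S\neq\mathbb H^2$ have rank one. Identify $\partial S$ with $N\cup\{\infty\}$, so that $A$ acts by dilations. The boundary map of a quasi-isometry $f$ fixing $\infty$ is Pansu differentiable almost everywhere, and its derivative is an automorphism of $N$ commuting with $A$. If almost every derivative acts on $N/[N,N]$ as a similarity, then $f$ is at bounded distance from an isometry \cite{Pa}.
\end{enumerate}

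\subsection{\bf Homogeneous dynamics}

The group $G\times G$ acts on the right on the compact space $Z=\Lambda\backslash G\times\Gamma\backslash G$.

\begin{enumerate}
\item[(D1)] If $H<G\times G$ is generated by unipotent one-parameter subgroups, the closure of each $H$-orbit in $Z$ is an orbit of a closed subgroup containing $H$ \cite{Ra}.

\item[(D2)] Let $\mu_n\to\mu$ be probability measures on $Z$, with each $\mu_n$ invariant and ergodic under a unipotent one-parameter subgroup. Then $\operatorname{supp}\mu$ is a single orbit of the stabilizer of $\mu$, and there are $g_n\to e$ with $\operatorname{supp}\mu_n\subset(\operatorname{supp}\mu)g_n$ for large $n$ \cite{MS}.

\item[(D3)] If $G$ is simple, every $N$-orbit in $\Gamma\backslash G$ is dense \cite{Ve}.

\item[(D4)] If $\Gamma$ is irreducible, it projects densely to each proper subproduct of $G$, and each $G_i$ is mixing on $\Gamma\backslash G$ \cite{HM}.
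\end{enumerate}

When $k=1$, the group $G$ is simple as an abstract group. By Goursat's lemma, a closed subgroup of $G\times G$ that surjects onto both factors is then either $G\times G$ or the graph of an automorphism.

\subsection{\bf Translation lengths in rank one}

Suppose $S$ has rank one. Since model spaces are geodesic, stability of quasi-geodesics gives
\begin{equation}\label{additive}
d_X(x,z)=d_X(x,y)+d_X(y,z)+O(1)\qquad\text{for } y\in[x,z]\subset S.
\end{equation}
The next lemma is standard; compare \cite{Fu}.

\begin{lem}\label{closing}
If $X,X'$ are model spaces for $\Gamma$ and $\tau_{X'}\le K\tau_X$ for some $K>0$, then $d_{X'}\le Kd_X+O(1)$. In particular,
$$r^-(X)d_0-O(1)\le d_X\le r^+(X)d_0+O(1),$$
and $X$ is coarsely symmetric if and only if $r^-(X)=r^+(X)$.
\end{lem}

\begin{proof}
Let $\phi_1,\phi_2,\phi_3$ be high powers of three elements of $\Gamma$ with six distinct fixed points at infinity. Suppose $d_0(o,\gamma o)$ is large. For some $i$, both $\angle_o(\gamma^{-1}o,\phi_io)$ and $\angle_o(\gamma o,\phi_i^{-1}o)$ are bounded below. The $\gamma\phi_i$-invariant broken geodesic through $o$, $\gamma o$, $\gamma\phi_io$ is then a uniform quasi-geodesic. So the axis of $\gamma\phi_i$ passes uniformly near $o$. By (\ref{additive}), $\tau_X(\gamma\phi_i)=d_X(o,\gamma o)+O(1)$, and likewise for $X'$. This proves the inequalities. For the last assertion, use also that $G$ is transitive on unit speed geodesics.
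\end{proof}

\section{\bf Proof of Theorem \ref{main} and applications}\label{sec-main}

Given an almost-isometry $f$, we study limits of the maps $\lambda f\gamma$. Unless $f$ is virtually equivariant, we produce a whole coset $FG$ of almost-isometries with a common additive constant. This forces coarse symmetry, since $d_Y(Fgx,Fgy)$ is then uniformly close both to $d_X(x,y)$ and to $d_X(gx,gy)$.

For irreducible $S$ we zoom in at a point of differentiability, as in Tukia \cite{Tu} and Schwartz \cite{Sc}, and then apply Ratner's theorem. Differentiation is not available on hyperbolic plane factors, so products need a different argument.

\subsection{Irreducible symmetric spaces}

\begin{prop}\label{simple}
Let $S\ne\mathbb H^2$ be irreducible, and let $f:X\to Y$ be a $(K,C)$-quasi-isometry that is not virtually equivariant. Then there are a constant $C'$ and a map $F:S\to S$ such that
\begin{itemize}
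\item $F$ takes some geodesic of $S$ isometrically onto a geodesic, and
\item $g'Fg$ is a $(K,C')$-quasi-isometry $X\to Y$ for all $g,g'\in G$.
\end{itemize}
\end{prop}

\begin{proof}
First suppose $f\sim s\in\Isom(S)$, and let $H=\{(shs^{-1},h):h\in G\}$. The $H$-orbit of $(\Lambda,\Gamma)\in Z$ is not closed, as otherwise $s\Gamma s^{-1}\cap\Lambda$ would be a lattice. By (D1) and Goursat's lemma it is dense. The identity
$$\lambda s\gamma^{-1}=(\lambda shs^{-1})\,s\,(\gamma h)^{-1}$$
shows that $\Lambda s\Gamma$ is dense in $GsG$. By Lemma \ref{limits} we may take $F=s$.

Now suppose $f$ is not at bounded distance from an isometry. By (Q1), $S$ has rank one. We may assume $f$ is Lipschitz. By (Q5), there are $p,p'\in G$ such that the boundary map of $f_1=p'^{-1}fp$ fixes $\infty$ and $e\in N$, and has a derivative $\theta$ at $e$ that is not a similarity on $N/[N,N]$. Define
$$F(na\,o)=\theta(n)a\,o\qquad(n\in N,\ a\in A).$$
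This map comes from an automorphism of $NA$, so it is bi-Lipschitz. It fixes the geodesic $Ao$ pointwise, has boundary map $\theta$, and satisfies $\theta(n)Fn^{-1}=F$.

Let $a_t\in A$ translate towards $e\in\partial S$. The boundary maps of $a_{-t}f_1a_t$ converge to $\theta$ as $t\to\infty$. Looking at three boundary points shows that these uniform quasi-isometries move $o$ a bounded amount. So they subconverge to a map $f_2$ with boundary map $\theta$, and hence $f_2\sim F$. Write $pa_t=\gamma_tq_t$ and $p'a_t=\lambda_tq_t'$, with $\gamma_t\in\Gamma$, $\lambda_t\in\Lambda$, and $q_t,q_t'$ bounded. Along a subsequence $q_t\to q$, $q_t'\to q'$, and
$$\lambda_t^{-1}f\gamma_t=q_t'(a_{-t}f_1a_t)q_t^{-1}\longrightarrow q'f_2q^{-1}.$$
By Lemma \ref{limits}, $q'Fq^{-1}$ is a quasi-isometry $X\to Y$ with multiplicative constant $K$.

Consider the unipotent group $U=\{(\theta(n),n):n\in N\}$. By (D1), the closure of $(\Lambda q',\Gamma q)U$ is an orbit of a closed subgroup $L\supset U$. By (D3) this compact set projects onto both factors of $Z$. As the lattices are countable, $L$ surjects onto both factors of $G\times G$.

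Suppose $L$ is the graph of an automorphism. Then $\theta$ is conjugation by an isometry that normalizes $N$, and so fixes $\infty$. Such an isometry is the product of an element of $NA$ and an isometry fixing $Ao$ pointwise. It therefore acts on $N/[N,N]$ as a similarity, contrary to the choice of $\theta$.

Hence $L=G\times G$. It follows that the maps
$$\lambda(q'Fq^{-1})\gamma^{-1}=\big(\lambda q'\theta(n)\big)\,F\,(\gamma qn)^{-1}$$
are dense in $GFG$. Lemma \ref{limits} completes the proof.
\end{proof}

Taking $K=1$ proves Theorem \ref{main} when $k=1$.

\subsection{Products}

Now let $k\geq2$, let $\Gamma$ be irreducible, and suppose $X$ is not coarsely symmetric. Write $S=S_1\times S'$ and $o=(o_1,o')$. We first show that an almost-isometry cannot move just one factor.

\begin{lem}\label{one-factor}
Let $\phi$ be a Lipschitz quasi-isometry of $S_1$. If $\Phi=\phi\times\Id_{S'}$ is an almost-isometry of $X$, then $\phi\sim\Id$.
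\end{lem}

\begin{proof}
For $h\in G$, the map $h\Phi h^{-1}$ depends only on the first coordinate of $h$. By (D4) it is a limit of $\Gamma$-conjugates of $\Phi$. So the maps $h\Phi h^{-1}$ are almost-isometries of $X$ with a common constant.

Suppose $\phi\not\sim\Id$. Choose $g_n,g_n'\in G_1$ with $g_n'o_1=\phi(g_no_1)$ and $d_0(g_no_1,g_n'o_1)\to\infty$. The maps $\Psi_n=g_n'^{-1}\Phi g_n$ fix $o$, so we may assume that they converge to a map $\Psi$.

Let $g\in G$. As $g_n^{-1}g_n'\to\infty$, mixing provides $h_n\in G$ and $\gamma_n,\gamma_n'\in\Gamma$ with $\gamma_nh_ng_n\to g^{-1}$ and $\gamma_n'h_ng_n'\to e$. Then
$$\gamma_n'(h_n\Phi h_n^{-1})\gamma_n^{-1}=(\gamma_n'h_ng_n')\,\Psi_n\,(\gamma_nh_ng_n)^{-1}\longrightarrow\Psi g.$$
By Lemma \ref{limits}, the coset $\Psi G$ consists of almost-isometries with a common constant. So $X$ is coarsely symmetric, a contradiction.
\end{proof}

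\begin{lem}\label{discrete}
For each $C$ there is $R$ with the following property. If a $C$-almost-isometry $\Phi$ of $X$ moves each point of the ball $B(o,R)$ by at most $C$, then $\Phi\sim\Id$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $\Phi_n$ for $R=n$. After enlarging $C$, we may assume that they are uniformly Lipschitz and have the form given in (Q1). For large $n$ the permutation is trivial. After passing to a subsequence and renumbering the factors, we have $\Phi_n=\phi_n\times\psi_n$ on $S_1\times S'$, with $\phi_n\not\sim\Id$.

Choose $D\ge C$ satisfying (Q2) for the quasi-isometry constants of the $\phi_n$. The displacement of $\phi_n$ is continuous, unbounded, and at most $C$ at $o_1$. So it equals $D+1$ at some point $x_n$. Choose $\gamma_n\in\Gamma$ so that $\gamma_n(x_n,o')$ stays bounded. A subsequence of $\gamma_n\Phi_n\gamma_n^{-1}$ converges to an almost-isometry $\phi\times\psi$ of $X$.

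The map $\phi$ moves some point by $D+1$, so $\phi\not\sim\Id$. The $S'$-component of $\gamma_n$ moves $o'$ a bounded amount, so $\psi$ moves every point by at most $C$. Thus $\phi\times\Id$ is an almost-isometry of $X$, contradicting Lemma \ref{one-factor}.
\end{proof}

\subsection{Concluding the proof}

Keep the assumptions of the last subsection. Let $f:X\to Y$ be a Lipschitz almost-isometry, with coarse inverse $\bar f$. For each $\gamma\in\Gamma$ choose $\lambda_\gamma\in\Lambda$ so that $f_\gamma=\lambda_\gamma f\gamma$ takes $o$ into a fixed compact set. Put $\bar f_\gamma=\gamma^{-1}\bar f\lambda_\gamma^{-1}$.

There is $C$ such that each $\bar f_{\gamma'}f_\gamma$ is a $C$-almost-isometry of $X$, and moves $x$ by at most $C$ whenever $d_0(f_\gamma x,f_{\gamma'}x)\le1$. Take $R$ from Lemma \ref{discrete}. By Arzel\`a--Ascoli, the maps $f_\gamma$ can be divided into finitely many families, so that two maps in one family are within distance $1$ on $B(o,R)$. By the lemma, two such maps are equivalent.

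So the coset $\Lambda[f]$ has a finite orbit under right multiplication by $\Gamma$ on $\Lambda\backslash QI(S)$. Let $\Gamma_0$ be its stabilizer. Conjugation by $[f]$ gives an injective homomorphism $\rho:\Gamma_0\to\Lambda$ with $f\gamma\sim\rho(\gamma)f$. Applying (Q2) to $\bar f\rho(\gamma)^{-1}f\gamma$ bounds the distance between these two maps independently of $\gamma$. As $f$ is coarsely onto, $\rho(\Gamma_0)$ acts cocompactly, and so has finite index in $\Lambda$. Thus $f$ is virtually equivariant. Together with (Q4), this proves Theorem \ref{main}. \qed

\subsection{Application -- multiplicative constants}

Here $S\neq\mathbb H^2$ has rank one. We need the equidistribution of Hecke points, and recall its proof following Eskin and Oh \cite{EO}.

\begin{lem}\label{hecke}
Let $s_n\in G$ lie in distinct double cosets $\Lambda s_n\Gamma$, with $s_n\Gamma s_n^{-1}$ commensurable with $\Lambda$. For continuous $\varphi$ on $\Lambda\backslash G$, let $T_n\varphi(\Gamma g)$ be the mean of $\varphi(\Lambda sg)$ over the finitely many cosets $\Lambda s\subset\Lambda s_n\Gamma$. Then $T_n\varphi$ converges uniformly to the Haar mean $\int\varphi$.
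\end{lem}

\begin{proof}
Let $\Delta<G\times G$ be the diagonal, a maximal and self-normalizing subgroup. The orbits $O_n=(\Lambda s_n,\Gamma)\Delta$ are closed and distinct. Their invariant probability measures $\mu_n$ satisfy the hypothesis of (D2), by mixing.

Let $\mu$ be a limit of a subsequence. Its stabilizer contains $\Delta$. If it equals $\Delta$, then $\operatorname{supp}\mu$ is a closed $\Delta$-orbit $O$, and $O_n\subset Og_n$. Comparing tangent spaces shows that $g_n$ normalizes $\Delta$. So $O_n=O$ for infinitely many $n$, which is absurd. Hence $\mu_n$ tends to the Haar measure of $Z$, and $T_n\varphi\to\int\varphi$ weakly. Since $T_n$ commutes with right translations, the functions $T_n\varphi$ are equicontinuous, and the convergence is uniform.
\end{proof}

\begin{lem}\label{finite}
If the maps $s_n$ in Lemma \ref{hecke} are $(K_n,C_n)$-quasi-isometries $X\to Y$ with $K_n\to1$, then $X$ is coarsely symmetric.
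\end{lem}

\begin{proof}
Parametrize $A$ so that $a_to$ has unit speed, and let $R>0$. The function $\Lambda g\mapsto d_Y(go,ga_Ro)$ has local oscillation bounded independently of $R$. A partition of unity gives a continuous function $\varphi_R$ at distance $O(1)$ from it, uniformly in $R$.

Let $\gamma\in\Gamma$ have axis $t\mapsto ga_to$. For $s\in s_n\Gamma$, equation (\ref{additive}) gives
$$\frac{d_Y(sgo,sga_{mR}o)}{mR}=\frac1{mR}\sum_{j=0}^{m-1}\varphi_R(\Lambda sga_{jR})+O(1/R).$$
As $m\to\infty$, all limit points of the left side lie between $r_X(\gamma)/K_n$ and $K_nr_X(\gamma)$. Average over the cosets $\Lambda s$, let $m\to\infty$, and then let $n\to\infty$. By Lemma \ref{hecke},
$$r_X(\gamma)=\frac1R\int\varphi_R+O(1/R).$$
Letting $R\to\infty$ shows that $r_X$ is constant. Now apply Lemma \ref{closing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
(1) Let $f$ be a $(K,C)$-quasi-isometry that is not virtually equivariant, and take $F$ from Proposition \ref{simple}. Given nontrivial $\gamma\in\Gamma$ and $\lambda\in\Lambda$, some map $g'Fg$ takes the axis of $\gamma$ isometrically onto the axis of $\lambda$. Hence $r_X(\gamma)/K\le r_Y(\lambda)\le Kr_X(\gamma)$, and so $K\ge K_*$. Conversely, by Lemma \ref{closing}, every element of $G$ is a quasi-isometry $X\to Y$ with multiplicative constant $K_*$. Only countably many of these are virtually equivariant.

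(2) Here $r^-(X)<r^+(X)$, so $K_*>1$. By (1) and (Q4), quasi-isometries with constant below $K_*$ are represented by isometries of $S$ that commensurate $\Gamma$ with $\Lambda$. For small $\epsilon$, those with constant at most $1+\epsilon$ form finitely many double cosets. Otherwise we could choose a sequence of them in distinct double cosets and in one component of $\Isom(S)$, with constants tending to one. After conjugating $\Lambda$, this would contradict Lemma \ref{finite}.

Decrease $\epsilon$ so that each remaining double coset admits every multiplicative constant greater than one. Its elements then preserve translation lengths on a finite index subgroup, and are almost-isometries by Lemma \ref{closing}. Taking $Y=X$, we see that $AI(X)<\Isom(S)$ is a finite union of double cosets of $\Gamma$, each a finite union of cosets. So $[AI(X):\Gamma]<\infty$.

(3) If either space is not coarsely symmetric, apply (2). Otherwise $d_X=rd_0+O(1)$ and $d_Y=r'd_0+O(1)$. No isometry of $S$ then has multiplicative constant below $K_*=\max\{r/r',r'/r\}$. By (1), no quasi-isometry does. Hence $r=r'$.
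\end{proof}

\subsection{Application -- negatively curved manifolds}

\begin{proof}[Proof of Theorem \ref{manifolds}]
Lemma \ref{closing} gives (3)$\Rightarrow$(1), and (1)$\Rightarrow$(2) is trivial. Assume (2). By (Q3), both fundamental groups are lattices for the same rank one space $S\neq\mathbb H^2$. By Theorem \ref{gap}(3), the universal covers are almost-isometric.

If one of them is not coarsely symmetric, Theorem \ref{main} shows that the almost-isometry is virtually equivariant. The corresponding finite covers then have the same marked length spectrum.

If $\tilde M$ is coarsely symmetric, then the marked length spectrum of $M$ is that of a rescaled locally symmetric metric. By Hamenst\"adt \cite{Ham} and Besson--Courtois--Gallot \cite{BCG}, $M$ is isometric to that locally symmetric manifold. So if both covers are coarsely symmetric, they are rescaled copies of $S$. The scales agree by the proof of Theorem \ref{gap}(3). This proves (3). The last assertion now follows from Theorem \ref{gap}(2).
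\end{proof}

\begin{proof}[Proof of Corollary \ref{isometric}]
If $g$ is locally symmetric, both parts follow from Theorem \ref{manifolds}, \cite{Ham,BCG} and Mostow rigidity. Assume it is not, and put $\Gamma=\pi_1(M)$.

(1) An almost-isometry $(\tilde M,\tilde g')\to(\tilde M,\tilde g)$ is represented by some $s\in\Isom(S)$. The group $s\Gamma s^{-1}$ lies in the lattice $AI(\tilde M,\tilde g)$, with index fixed by covolume. There are finitely many subgroups of this index, and $\Gamma$ has finite index in its normalizer. So there are finitely many possible cosets $s\Gamma$, and each determines the marked length spectrum of $g'$. If $g'$ is close enough to $g$, that spectrum must be the one of $g$. By Guillarmou and Lefeuvre \cite{GL}, a metric that is close enough to $g$ and has the same marked length spectrum is isometric to $g$.

(2) The almost-isometry is represented by an isometry of $S$ commensurating the lattices. It identifies $g$ and $g'$ with conformal metrics on a common finite cover, having the same marked length spectrum. These coincide, by Katok \cite{Ka}.
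\end{proof}

\section{\bf AIs and word metrics}\label{sec-word}

A {\it model graph} is a model space that is a locally finite graph with edges of length one, on which the group acts by automorphisms. In this section $S$ is arbitrary.

\begin{thm}\label{graphs}
A model graph for a lattice in $\Isom(S)$ is never coarsely symmetric.
\end{thm}

In rank one this is known, because translation lengths in the graph are rational with bounded denominators; compare \cite{GMM}. That argument depends on hyperbolicity. We instead count segments calibrated by a corrected Busemann function, an idea taken from ergodic optimization \cite{Ma,BR}. Coarse symmetry forces their number to grow at least as fast as a $G_o$-orbit in $S$. The finiteness of the set of vertex orbits forces it to grow more slowly.

\subsection{Setting up}

Suppose that $X$ is a coarsely symmetric model graph for a torsion-free lattice $\Gamma<G$. The action on the vertex set $V$ is free, so we may identify $V$ equivariantly with a finite union of $\Gamma$-orbits in $S$. Let $d$ be the graph metric on $V$. It is at bounded distance from the $G$-invariant pseudometric $D(x,y)=\sup_{g\in G}d_X(gx,gy)$. Below, $c$ and $C$ are positive constants that may change from line to line.

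Let $\mathfrak a^+$ be the closed positive Weyl chamber. For a unit vector $a\in\mathfrak a^+$, subadditivity gives
$$\ell(a):=\lim_{t\to\infty}\frac{D(o,\exp(ta)o)}t=\inf_{t>0}\frac{D(o,\exp(ta)o)}t .$$
The function $\ell$ is positive and continuous, as $D$ is quasi-isometric to $d_0$. Rescale $d_0$ so that its minimum is $1$, and fix a unit vector $a$ attaining it. Then
\begin{equation}\label{normal}
d\ge d_0-C\ \text{ on }V,\qquad D(o,\exp(Ta)o)=T+o(T).
\end{equation}

Let $\xi_0$ be the endpoint of the ray $\exp(ta)o$. Its orbit $\B=G\xi_0=G_o\xi_0$ is a compact connected real analytic manifold of positive dimension. Give $\B$ a $G_o$-invariant Riemannian distance $|\xi-\eta|$ and the invariant probability measure $\nu$. For $\xi=k\xi_0$ with $k\in G_o$, put $c_\xi(t)=k\exp(ta)o$ for $t\in\mathbb R$. Let $b_\xi$ be the Busemann function with $b_\xi(c_\xi(t))=-t$. Finally, let $h=\sum_{\alpha>0}m_\alpha\alpha(a)>0$, where $m_\alpha$ is the multiplicity of the restricted root $\alpha$.

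We use the standard linear description of Busemann functions; see \cite{Ti,BQ}. Let $\Theta$ be the set of simple roots with $\alpha(a)>0$. For each $\alpha\in\Theta$ there is a real representation $\rho_\alpha$ of $G$ with these properties:
\begin{itemize}
\item for a suitable inner product, $G_o$ acts orthogonally and $A$ acts symmetrically;
\item the highest restricted weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$, and its weight space is spanned by one unit vector $v_\alpha$;
\item every other weight is at most $\chi_\alpha-\alpha$ on $\mathfrak a^+$.
\end{itemize}
We have $\langle a,\cdot\rangle=\sum_{\alpha\in\Theta} t_\alpha\chi_\alpha$ with all $t_\alpha>0$. The vectors $v_\alpha(k\xi_0)=\pm\rho_\alpha(k)v_\alpha$ define an equivariant analytic embedding of $\B$ in a product of projective spaces. For $g\in G_o\exp(\mu)G_o$ with $\mu\in\mathfrak a^+$,
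\begin{equation}\label{busemann}
\begin{split}
b_\xi(g^{-1}o)&=\sum_{\alpha\in\Theta} t_\alpha\log\|\rho_\alpha(g)v_\alpha(\xi)\|\\
&\le\sum_{\alpha\in\Theta} t_\alpha\log\|\rho_\alpha(g)\|=\langle a,\mu\rangle\le|\mu|=d_0(o,go).
\end{split}
\end{equation}

\subsection{Calibrated pairs}

For $\xi\in\B$ and $x\in V$, define
$$H_\xi(x)=\sup_{y\in V}\big(b_\xi(y)-d(x,y)\big),\qquad u(x,\xi)=H_\xi(x)-b_\xi(x).$$
By (\ref{normal}), $0\le u\le C$. The function $H_\xi$ is $1$-Lipschitz for $d$, and $u$ is $\Gamma$-invariant.

\begin{lem}\label{lipschitz}
If $g\in G$ and $gx=o$, then $|u(x,\xi)-u(x,\eta)|\le C|g\xi-g\eta|$.
\end{lem}

\begin{proof}
We have $u(x,\xi)=\sup_y\big(b_{g\xi}(gy)-d(x,y)\big)$, and only nonnegative terms matter. Take such a term, and write $gy=p^{-1}o$ with $p\in G$. By (\ref{normal}), $b_{g\xi}(p^{-1}o)\ge d_0(o,po)-C$. Then (\ref{busemann}) forces
$$\|\rho_\alpha(p)v_\alpha(g\xi)\|\ge c\|\rho_\alpha(p)\|\qquad\text{for all }\alpha\in\Theta.$$
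Hence $\zeta\mapsto b_\zeta(gy)$ is uniformly Lipschitz on a ball of uniform radius about $g\xi$. It follows that $u(x,\eta)\ge u(x,\xi)-C|g\xi-g\eta|$ when $g\eta$ lies in this ball. The lemma follows by symmetry and the boundedness of $u$.
\end{proof}

Call $(y,z)\in V\times V$ a {\it calibrated pair of length $L$} if
$$d(y,z)=L=H_\xi(y)-H_\xi(z)\qquad\text{for some }\xi\in\B.$$
This notion is $\Gamma$-invariant. Let $W_L$ be the number of $\Gamma$-orbits of such pairs.

\begin{lem}\label{lower}
For every integer $L\geq1$, we have $W_L\ge e^{hL}$.
\end{lem}

\begin{proof}
Fix $L$. There are finitely many orbits of pairs at distance $L$, and $H_\xi$ is continuous in $\xi$. So there is $\delta>0$ such that every noncalibrated pair at distance $L$ satisfies $H_\xi(y)-H_\xi(z)\le L-\delta$ for all $\xi$.

In polar coordinates the volume density of $S$ is proportional to $\prod_{\alpha>0}\sinh^{m_\alpha}\alpha(\mu)$. So the $1$-neighborhood of $\{c_\xi(T):\xi\in\B\}$ has volume at least $ce^{hT}$. Hence at least $ce^{hT}$ vertices lie within a fixed distance of this set.

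Fix $x_0\in V$, and let $z$ be one of these vertices, near $c_\xi(T)$. Then $d(x_0,z)\le T+o(T)$ by (\ref{normal}), while $H_\xi(x_0)-H_\xi(z)\ge T-C$. Cut a shortest edge path from $x_0$ to $z$ into blocks of length $L$ and a shorter remainder. Each noncalibrated block loses $\delta$, so there are only $o(T)$ of them, uniformly in $z$.

We count the possible $z$ by choosing the endpoints of the blocks in turn. There are $e^{o(T)}$ choices for the length of the path and the positions of the noncalibrated blocks. A calibrated block has at most $W_L$ possible endpoints, because the action is free. Any other block has boundedly many. Thus
$$ce^{hT}\le e^{o(T)}\max\{1,W_L\}^{T/L}.$$
Letting $T\to\infty$ proves the lemma.
\end{proof}

\subsection{A measure estimate}

Define $\beta:\B\times\B\to[-\infty,0]$ by
$$\beta(\zeta,\xi)=\sum_{\alpha\in\Theta} t_\alpha\log|\langle v_\alpha(\zeta),v_\alpha(\xi)\rangle|.$$
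It vanishes exactly on the diagonal, and is analytic wherever it is finite. Fix $x\in V$, and put
$$w(\xi)=H_\xi(x),\qquad m(\zeta)=\min_{\eta\in\B}\big(w(\eta)-\beta(\zeta,\eta)\big).$$
By Lemma \ref{lipschitz}, $w$ is Lipschitz. Comparison with $\eta=\zeta$ shows that a minimizer satisfies $\beta(\zeta,\eta)\ge\min w-\max w$. It follows that $m$ is Lipschitz too. For $0<t\le1$, let
$$E(t)=\{(\zeta,\xi): 0\le w(\xi)-m(\zeta)-\beta(\zeta,\xi)\le t\}.$$
The first inequality holds for all pairs. On $E(1)$ the function $\beta$ is bounded below, so the middle expression is Lipschitz on a neighborhood of $E(1)$.

\begin{lem}\label{thin}
There is $\sigma>0$ such that $(\nu\times\nu)(E(t))\le Ct^\sigma$.
\end{lem}

\begin{proof}
Let $Q$ be the set of $(\zeta,\zeta',\xi,\xi')$ with $\{\zeta,\zeta'\}\times\{\xi,\xi'\}\subset E(t)$. Two applications of Cauchy--Schwarz give $\nu^4(Q)\ge(\nu\times\nu)(E(t))^4$. Consider
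$$J=\beta(\zeta,\xi)-\beta(\zeta,\xi')-\beta(\zeta',\xi)+\beta(\zeta',\xi').$$
On $Q$ we have $|J|\le2t$, because $w$ and $m$ cancel in the alternating sum. Also, $Q$ lies in a fixed compact subset of the open set where all four terms are finite.

We claim that $J$ is nowhere locally constant on this open set. Let $P$ be the product of the squares of all the inner products occurring in $J$. Then $P\,dJ$ extends to an analytic form on the connected manifold $\B^4$. This form is not identically zero, since $J(\zeta,\zeta',\zeta,\zeta')=-2\beta(\zeta,\zeta')$ vanishes at $\zeta'=\zeta$ and is positive at all other nearby $\zeta'$. So it vanishes on no open set, proving the claim.

By Weierstrass preparation, an analytic function that is nowhere locally zero has sublevel sets $\{|J|\le2t\}$ of measure $O(t^{\sigma'})$ in any given compact set, for some $\sigma'>0$. Take $\sigma=\sigma'/4$.
\end{proof}

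\subsection{Counting through a midpoint}

The next lemma contradicts Lemma \ref{lower}, and so completes the proof of Theorem \ref{graphs}.

\begin{lem}\label{upper}
For large $L$, we have $W_{2L}<e^{2hL}$.
\end{lem}

\begin{proof}
All constants in this proof are independent of $L$. Put $\kappa=\frac12\min_{\alpha\in\Theta}\alpha(a)$ and $\epsilon=e^{-\kappa L}$.

Let $(y,z)$ be a pair of length $2L$ calibrated by $\xi$, and let $x$ be the midpoint of a shortest edge path between them. Translating by $\Gamma$, we may assume that $x$ belongs to a fixed finite set. So it suffices to count pairs for one fixed $x$. Since $H_\xi$ is $1$-Lipschitz,
$$H_\xi(y)-H_\xi(x)=L=H_\xi(x)-H_\xi(z).$$
Consequently $b_\xi(y)=L+O(1)$ and $b_\xi(z)=-L+O(1)$. By (\ref{normal}), both $y$ and $z$ lie in $B(o,L+C)$.

\smallskip
\noindent\underline{Step 1: locating $y$ and $z$.} Since $S$ is CAT(0), the function $t\mapsto d_0(z,c_\xi(t))^2-t^2$ is convex. Its slope at $+\infty$ is $2b_\xi(z)$. Therefore
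$$d_0(z,c_\xi(L))^2\le d_0(z,o)^2+2Lb_\xi(z)+L^2=O(L).$$
Write $y=g^{-1}o$, where $g=\exp(\mu)k^{-1}$ with $\mu\in\mathfrak a^+$ and $k\in G_o$, and put $\zeta=k\xi_0$. By (\ref{busemann}),
$$L-C\le b_\xi(y)\le\langle a,\mu\rangle\le|\mu|\le L+C.$$
Hence $|\mu-La|=O(\sqrt L)$. We have shown that
\begin{equation}\label{locate}
d_0(y,c_\zeta(-L))=O(\sqrt L),\qquad d_0(z,c_\xi(L))=O(\sqrt L).
\end{equation}

\smallskip
\noindent\underline{Step 2: $(\zeta,\xi)\in E(C\epsilon)$.} For large $L$ we have $\alpha(\mu)\ge\kappa L$ for all $\alpha\in\Theta$. So for unit vectors $v$,
$$\rho_\alpha(g)v=e^{\chi_\alpha(\mu)}\big(\pm\langle v_\alpha(\zeta),v\rangle v_\alpha+O(\epsilon)\big).$$
As $b_\xi(y)\ge\langle a,\mu\rangle-C$, it follows that $\beta(\zeta,\xi)\ge-B$ for a constant $B$. We may take $B\geq\max w-\min w$. For every $\eta$ with $\beta(\zeta,\eta)\ge-B$, the same formula gives
$$b_\eta(y)=\langle a,\mu\rangle+\beta(\zeta,\eta)+O(\epsilon),\qquad|g\eta-\xi_0|=O(\epsilon).$$
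By Lemma \ref{lipschitz}, $u(y,\eta)=u(y,\xi)+O(\epsilon)$ for such $\eta$. Thus
\begin{align*}
w(\eta)\ \ge\ H_\eta(y)-L&=H_\xi(y)-L+\beta(\zeta,\eta)-\beta(\zeta,\xi)+O(\epsilon)\\
&=w(\xi)+\beta(\zeta,\eta)-\beta(\zeta,\xi)+O(\epsilon).
\end{align*}
Taking for $\eta$ a minimizer in the definition of $m(\zeta)$ gives $(\zeta,\xi)\in E(C\epsilon)$.

\smallskip
\noindent\underline{Step 3: counting.} Let $N^-$ be the unipotent group whose Lie algebra is the sum of the root spaces with $\alpha(a)<0$. The map $n\mapsto n\xi_0$ is a chart for $\B$. Fix a compact identity neighborhood $\mathcal U\subset N^-$. For each $\eta\in\B$ choose $k_\eta\in G_o$ with $k_\eta\xi_0=\eta$, and put
$$\Sh(\eta)=k_\eta\exp(La)\,\mathcal U\exp(-La)\,\xi_0.$$
This set lies within $C\epsilon$ of $\eta$, and has measure at least $ce^{-hL}$.

Let $\eta'=k_\eta n\xi_0\in\Sh(\eta)$, with $n\in\exp(La)\,\mathcal U\exp(-La)$. The ray $k_\eta n\exp(ta)o$ is asymptotic to $c_{\eta'}$. It is within $C$ of $o$ at time $0$, and within $C$ of $c_\eta(L)$ at time $L$. So $d_0(c_{\eta'}(L),c_\eta(L))\le C$. Applying the geodesic symmetry at $o$ gives the same bound at time $-L$.

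To the pair $(y,z)$ associate the set $\Sh(\zeta)\times\Sh(\xi)$. It has measure at least $ce^{-2hL}$, and by Step 2 it lies in $E(C\epsilon)$ for a larger $C$. Each of its points still satisfies (\ref{locate}). A ball of radius $O(\sqrt L)$ contains $e^{O(\sqrt L)}$ vertices, so each point of $\B\times\B$ lies in at most $e^{O(\sqrt L)}$ of these sets. By Lemma \ref{thin}, the number of pairs is at most
$$e^{2hL+O(\sqrt L)}\,(\nu\times\nu)(E(C\epsilon))\le e^{2hL-\sigma\kappa L+O(\sqrt L)}.$$
Summing over the finitely many $x$ proves the lemma.
\end{proof}

\subsection{Application -- Cayley graphs}

\begin{proof}[Proof of Theorem \ref{cayley}]
We may assume that the Lie group is noncompact; let $S$ be its symmetric space. By (Q3), both groups are lattices in $\Isom(S)$ modulo finite normal subgroups. Dividing the Cayley graphs by these subgroups gives almost-isometric model graphs $X$ and $Y$. If $\Gamma$ is irreducible and $S\neq\mathbb H^2$, Theorems \ref{main} and \ref{graphs} finish the proof.

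In general, by (Q1) we may conjugate $\Lambda$ and assume that the almost-isometry is a product map $f=\prod f_i$. For $I\subset\{1,\dots,k\}$, write $S_I$, $G_I$, $f_I$ for the partial products. After passing to finite index subgroups,
$$\Gamma=\prod_{I\in\mathcal P}\Gamma_I,\qquad\Lambda=\prod_{I\in\mathcal P'}\Lambda_I,$$
where $\mathcal P,\mathcal P'$ are partitions of $\{1,\dots,k\}$ and each factor is a torsion-free irreducible lattice in $G_I$. For $x,y\in S_I$, let $d_X^I(x,y)$ be the infimum of $d_X$ between the fibers of $S\to S_I$ over $x$ and $y$. Define $d_Y^I$ in the same way. Then $f_I$ carries $d_X^I$ to $d_Y^I$, up to bounded error.

Take $I\in\mathcal P$ with $S_I\neq\mathbb H^2$. The quotient $X_I$ of $X$ by the other factors of $\Gamma$ is a model graph for $\Gamma_I$, and its metric is $d_X^I$ up to bounded error. By Theorems \ref{main} and \ref{graphs} and by (Q4), $AI(X_I)$ is countable.

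The closure of the projection of $\Lambda$ to $G_I$ preserves $d_Y^I$ up to bounded error. Conjugation by $f_I$ embeds it in $AI(X_I)$. So this closure is countable. By (D4), no block of $\mathcal P'$ meets both $I$ and its complement.

Thus $\Lambda$ has a direct factor that is a lattice in $G_I$, with a model graph $Y_I$ almost-isometric to $X_I$. By Theorem \ref{main}, this factor is commensurable with a conjugate of $\Gamma_I$. In particular it is irreducible, so $I\in\mathcal P'$.

The same holds with $\Gamma$ and $\Lambda$ exchanged. Therefore $\mathcal P=\mathcal P'$, and corresponding factors are abstractly commensurable whenever $S_I\neq\mathbb H^2$. The remaining factors are closed hyperbolic surface groups, and any two of those are abstractly commensurable.
\end{proof}

\section{\bf Concluding remarks}\label{sec-remarks}

In rank one, Cayley graphs see more than the commensurability class. Suppose $S\neq\mathbb H^2$ has rank one, and that two lattices in $\Isom(S)$ have almost-isometric Cayley graphs. By Theorems \ref{gap}(2) and \ref{graphs}, they are conjugate into a single lattice. A commensurability class of arithmetic lattices in $\Isom(\mathbb H^3)$ contains infinitely many nonconjugate maximal lattices \cite{Bo}. No two of these have almost-isometric Cayley graphs. So the converse of Theorem \ref{cayley}, which is asserted in passing in \cite[Section 5]{KLS}, does not hold.

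\begin{ques}
Do any two finite index subgroups of one lattice have almost-isometric Cayley graphs?
\end{ques}

In higher rank, Theorem \ref{main} places $AI(X)$ inside the commensurator of $\Gamma$. Our proof that $AI(X)$ is discrete uses (\ref{additive}), which is not available there.

\begin{ques}
Let $X$ be a model space for an irreducible higher rank lattice, and suppose it is not coarsely symmetric. Is $AI(X)$ a lattice?
\end{ques}

Finally, our methods need a symmetric space in the background. They say nothing about negatively curved manifolds that are not of symmetric type, such as those of Gromov and Thurston.

\begin{ques}
Does Theorem \ref{manifolds} hold for every closed negatively curved manifold of dimension at least four?
\end{ques}

\end{document}
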